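\documentclass[12pt,reqno]{amsart}
\usepackage{mathtools,amssymb,enumerate,cite}
\usepackage[hmarginratio={1:1},scale=0.8]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\kn}{\mathcal K^n}
\newcommand{\ko}{\mathcal K_o^n}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\sn}{{S^{n-1}}}
\newcommand{\wt}{\widetilde}
\newcommand{\hm}{\mathcal H^{n-1}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\title{Firey's problem for chord measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Guo-Xi-Zhao proved existence for the $L_p$ chord Minkowski problem when $0\le p<1$, without symmetry assumptions. We show that if $n\ge4$, $1\le q\le n+1$, and the prescribed measure is uniform, then the only solution in this range of $p$ is a centered ball. No symmetry, regularity, or centering of the solution is assumed. The case $p=0$, $q=1$ is Firey's conjecture, of which we obtain a short new proof. The method also applies to torsional rigidity when $n\geq 7$, and to the first Dirichlet eigenvalue when $n$ is large.
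\end{abstract}

\maketitle

\section{Introduction}

The most basic uniqueness question attached to a Minkowski problem is whether uniform data force the solution to be round. For the cone volume measure, this question was raised by Firey \cite{Firey} in his study of the shapes of worn stones. He showed that an $o$-symmetric convex body whose support function $h$ satisfies
\begin{equation}\label{eq firey}
h^{1-p}\det(\nabla^2_\sn h+h\delta_{ij})=1
\end{equation}
with $p=0$ is a ball, and he conjectured that symmetry is not needed. The conjecture was proved in $\mathbb R^3$ by Andrews \cite{Andrews}. In higher dimensions, after the work of Guan-Ni \cite{GN} and Andrews-Guan-Ni \cite{AGN}, it was proved by Choi-Daskalopoulos \cite{CD} and Brendle-Choi-Daskalopoulos \cite{BCD}. The last paper treats all $-n<p<1$. Other proofs were later found by Saroglou \cite{Saroglou} and Ivaki-Milman \cite{IM}. For nonuniform data and $0\le p<1$, uniqueness can fail; see Chen-Li-Zhu \cite{CLZ1,CLZ2}.

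Volume is the member $q=1$ of the family of \emph{chord integrals} $I_q$ of integral geometry. Lutwak-Xi-Yang-Zhang \cite{LXYZ} differentiated $I_q$ and obtained the \emph{chord measure} $F_q(K,\cdot)$, together with the $L_p$ chord measures
\[
dF_{p,q}(K,\cdot)=h_K^{1-p}\,dF_q(K,\cdot).
\]
For $0\le p<1$, the Minkowski problem for $F_{p,q}$ was studied for even measures in \cite{LXYZ,XYZZ}. Guo-Xi-Zhao \cite{GXZ} removed the symmetry assumption from these existence theorems. Their solutions are general convex bodies, and the origin may lie on the boundary. This paper concerns uniqueness in that class.

\vskip 5pt
\noindent\textbf{Firey's problem for chord measures}. Let $0\le p<1$, and let $K$ be a convex body containing the origin. If $F_{p,q}(K,\cdot)$ is a multiple of the spherical Lebesgue measure, must $K$ be a centered ball?
\vskip 5pt

For smooth $K$, the hypothesis is the equation
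\begin{equation}\label{eq main}
h^{1-p}\,\wt V_{q-1}(K,\nabla h)\det(\nabla^2_\sn h+h\delta_{ij})=\text{const}.
\end{equation}
When $q>1$, the factor $\wt V_{q-1}(K,x)$ is a multiple of the Riesz potential $\int_K|x-y|^{q-1-n}dy$. The solutions of \eqref{eq main} are the bodies that shrink homothetically when the boundary moves with normal speed $(\kappa/\wt V_{q-1})^{1/(1-p)}$, where $\kappa$ is the Gauss curvature. For regularity results, see Hu-Huang-Lu \cite{HHL}.

For $1<q<n+1$ the equation is nonlocal, whereas the proofs in \cite{Andrews,BCD,Saroglou,IM} rely on the local form of \eqref{eq firey}. Inequalities of Brunn-Minkowski type do not settle the problem either. Such inequalities for chord integrals were recently obtained by Li-Wan-Zhang \cite{LWZ} and Liu-Lu-Sun \cite{LLS2}, and they govern uniqueness for $p\ge1$. Following the proof of the log Brunn-Minkowski conjecture in \cite{OpenAI}, Liu-Lu-Sun \cite{LLS1} established a logarithmic inequality for chord integrals. Logarithmic inequalities, however, compare $o$-symmetric bodies or, in the case of volume, bodies with centroid at the origin (Liu-Sun-Xiong \cite{LSX}). In Firey's problem the position of the origin is unknown, and this is the main difficulty. To our knowledge, the problem has been open for every $q\in(1,n+1)$.

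Our main result is the following.

\begin{theorem}\label{thm chord}
Let $n\ge4$, $0\le p<1$, and $1\le q\le n+1$. Suppose $K\in\kn$ with $o\in K$, and $F_{p,q}(K,\cdot)$ is a multiple of the spherical Lebesgue measure. Then $K$ is a ball centered at the origin.
\end{theorem}

By homogeneity, the $L_p$ chord Minkowski problem with uniform data therefore has exactly one solution. This includes the chord log-Minkowski problem in the whole range $1<q<n+1$ considered in \cite{LXYZ,GXZ}. We have not been able to settle dimensions $2$ and $3$ for $1<q<n+1$; see Remark \ref{remark low}.

The proof uses only a few properties of $I_q$, and Theorem \ref{thm chord} is a special case of a rigidity theorem for general functionals, Theorem \ref{thm general}. That theorem also applies to the torsion measure and to the measure associated with the first Dirichlet eigenvalue, both recalled in Section \ref{sec variational}. Firey's problem for these measures was introduced by Crasta-Fragal\`a \cite{CF}, who treated centrally symmetric bodies.

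\begin{theorem}\label{thm torsion}
Let $0\le p<1$ and $K\in\kn$ with $o\in K$. Let $F$ be the torsion measure of $K$ and $n\ge7$, or let $F$ be the first eigenvalue measure of $K$ and $n\ge n_0$, where $n_0$ is an absolute constant. If $h_K^{1-p}dF$ is a multiple of the spherical Lebesgue measure, then $K$ is a ball centered at the origin.
\end{theorem}

We describe the argument for $p=0$. An isoperimetric inequality for $I_q$ shows that the harmonic mean of $h$ is at most the volume radius of $K$. If the origin is the Santal\'o point of $K$, then the Blaschke-Santal\'o inequality gives the opposite bound, and $K$ is a ball. The use of that inequality in the symmetric case goes back to Firey; see also \cite{AGN,CF}. We pass to the general case in two steps.

In Section \ref{sec origin}, we show that the origin cannot be too close to $\partial K$. The equation makes the origin the barycenter of an explicit measure on $\partial K$. This allows us to apply the Blaschke-Santal\'o inequality to a \emph{projective image} of $K$, and the result is a reverse H\"older inequality for $1/h$. Polarity and infinitesimal projective maps also play a role in \cite{Saroglou} and \cite{IM}, in a different way. When $q=1$, this step alone proves Firey's conjecture for all $n\ge3$; see Remark \ref{remark firey}.

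In Section \ref{sec santalo}, we show that the required consequence of the Blaschke-Santal\'o inequality remains true, with its sharp constant, as long as the origin is not exponentially close to $\partial K$. The two steps are combined in Section \ref{sec proofs}.

\section{Preliminaries}

This section fixes notation and lists the known results that we use.

\subsection{Convex bodies and polarity}

Our reference is Schneider \cite{Schneider}. We write $\kn$ for the class of compact convex sets in $\rn$ with nonempty interior, and $\ko$ for those having $o$ as an interior point. The unit ball is $B$ and its volume is $\omega_n$. The \emph{volume radius} of $K$ is
\[
r(K)=(V(K)/\omega_n)^{1/n}.
\]
We denote by $\theta$ the rotation invariant probability measure on $\sn$, and we set
\[
\av{f}=\int_\sn f(u)\,d\theta(u).
\]

The support function $h_K$ is regarded as a $1$-homogeneous function on $\rn$, and $\nabla h_K$ is its Euclidean gradient. The Gauss map $\nu_K$ is defined $\hm$-almost everywhere on $\partial K$. If $h_K$ is differentiable at $\nu_K(x)$, then $\nabla h_K(\nu_K(x))=x$.

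The polar body of $K\in\ko$ is denoted by $K^*$. Its volume is $V(K^*)=\omega_n\av{h_K^{-n}}$. If $M\in\ko$ has its centroid at the origin, then $-M\subset nM$, and the \emph{Blaschke-Santal\'o inequality} states that
\begin{equation}\label{eq BS}
V(M)V(M^*)\le\omega_n^2,
\end{equation}
with equality if and only if $M$ is an ellipsoid. Each $K\in\kn$ has a unique interior point $z$, its \emph{Santal\'o point}, for which $(K-z)^*$ has its centroid at the origin. See \cite[Section 10.5]{Schneider}. In terms of $k=h_{K-z}$, these facts give
\begin{equation}\label{eq k}
\av{k^{-n}}\le r(K)^{-n},\qquad k(-u)\le nk(u),
\end{equation}
and equality holds in the first inequality only if $K$ is an ellipsoid with center $z$.

\subsection{Chord integrals and chord measures}

The facts in this subsection are from \cite{LXYZ}. For $x\in K$ and $d\ge0$, let
\[
\wt V_d(K,x)=\frac1n\int_{\{\rho_{K,x}>0\}}\rho_{K,x}(u)^d\,du,\qquad \rho_{K,x}(u)=\max\{t:x+tu\in K\},
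\]
where $du$ is the spherical Lebesgue measure. In particular, $\wt V_n(K,x)=V(K)$. The chord integral $I_q(K)$ is the integral of $|K\cap\ell|^q$ over all lines $\ell$. It is translation invariant and homogeneous of degree $n+q-1$. We have $I_1=V$ and
\begin{equation}\label{eq riesz}
I_q(K)=\frac{q(q-1)}{n\omega_n}\int_K\int_K|x-y|^{q-1-n}\,dx\,dy,\qquad q>1.
\end{equation}
The chord measure is
\[
F_q(K,\eta)=\frac{2q}{\omega_n}\int_{\nu_K^{-1}(\eta)}\wt V_{q-1}(K,x)\,d\hm(x),
\]
and for all $K,L\in\kn$,
\begin{equation}\label{eq variation}
\frac{d}{dt}\bigg|_{t=0^+}I_q(K+tL)=\int_\sn h_L\,dF_q(K,\cdot).
\end{equation}

\subsection{Admissible functionals}

Let $0\le d\le n$ and $\Lambda\ge1$. We call $I:\kn\to(0,\infty)$ \emph{$(d,\Lambda)$-admissible} if it has the following properties.
\begin{enumerate}
\item[(A1)] $I$ is translation invariant and homogeneous of degree $n+d$, and $I(B)=1$.
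\item[(A2)] $I((1-t)K+tL)\ge I(K)^{1-t}I(L)^t$ for $K,L\in\kn$ and $0<t<1$.
\item[(A3)] $I(K)\le r(K)^{n+d}$.
\item[(A4)] For each $K\in\kn$ there is a Borel function $\Phi_K\geq0$ on $\partial K$ such that the measure
\[
F_K(\eta)=\frac1{n\omega_n}\int_{\nu_K^{-1}(\eta)}\Phi_K\,d\hm
\]
satisfies $\frac{d}{dt}\big|_{t=0^+}I(K+tL)=(n+d)\int h_L\,dF_K$ for all $L\in\kn$.
\item[(A5)] $\Phi_K\le\Lambda\,r(K)^d$ almost everywhere on $\partial K$.
\end{enumerate}

The measure $F_K$ is homogeneous of degree $n+d-1$ in $K$. Writing $|F_K|$ for its total mass, we have
\begin{equation}\label{eq basic}
\int_\sn u\,dF_K(u)=o,\qquad \int_\sn h_K\,dF_K=I(K)\le I(K)^{\frac1{n+d}}|F_K|.
\end{equation}
The first identity follows by translating $L$ in (A4), and the second by taking $L=K$. For the inequality, let $L=I(K)^{1/(n+d)}B$. By (A2), $I((1-t)K+tL)\ge I(K)$, and we differentiate at $t=0$.

\section{Estimates for chord integrals}

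In this section we show that the normalized chord integrals are admissible, with a small constant $\Lambda$.

The first lemma is a Brunn-Minkowski inequality of the kind studied in \cite{LWZ,LLS2}, and we claim no novelty for it. We derive it from the theorem of Sadovsky-Zhang \cite{SZ}, which states that for $0<d\le n$ the functional $\wt V_d(\cdot,o)^{1/d}$ is concave under Minkowski addition on $o$-symmetric convex bodies.

\begin{lemma}\label{lemma BM}
If $1\le q\le n+1$, then $I_q$ satisfies {\rm(A2)}.
\end{lemma}

\begin{proof}
The case $q=1$ is the Brunn-Minkowski inequality, so let $q>1$. Put $g_K(y)=V(K\cap(K+y))$. For $e^s<V(K)$, the set $K[s]=\{g_K\ge e^s\}$ is an $o$-symmetric convex body. Let $f_K(s)=e^s\wt V_{q-1}(K[s],o)$ for such $s$, and $f_K(s)=0$ otherwise. By \eqref{eq riesz} and the layer cake formula,
\[
I_q(K)=c(n,q)\int_{\mathbb R}f_K(s)\,ds.
\]

Let $M=(1-t)K+tL$. The Brunn-Minkowski inequality gives
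\[
g_M((1-t)y+ty')\ge g_K(y)^{1-t}g_L(y')^t,
\]
and hence $M[(1-t)s+ts']\supset(1-t)K[s]+tL[s']$. By \cite{SZ},
\[
f_M((1-t)s+ts')\ge f_K(s)^{1-t}f_L(s')^t.
\]
The Pr\'ekopa-Leindler inequality completes the proof.
\end{proof}

\begin{lemma}\label{lemma admissible}
Let $n\geq 4$, $1\le q\le n+1$, and $d=q-1$. Then $I_q/I_q(B)$ is $(d,e^{n/(2e)})$-admissible. If $n=4$, it is also $(d,3/2)$-admissible.
\end{lemma}

\begin{proof}
Property (A1) is clear, (A2) is Lemma \ref{lemma BM}, and (A3) follows from \eqref{eq riesz} and the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}. By \eqref{eq variation}, property (A4) holds with
\[
\Phi_K(x)=\wt V_d(K,x)/\wt V_d(B,e_1).
\]
The normalization is checked by taking $K=L=B$.

It remains to prove (A5). For $x\in\partial K$, the function $\rho_{K,x}$ vanishes outside a closed hemisphere, and the average of $\rho_{K,x}^n$ over this hemisphere is $2r(K)^n$. By Jensen's inequality, the average of $\rho_{K,x}^d$ is at most $2^{d/n}r(K)^d$. For the unit ball, $\rho_{B,e_1}(u)=2|u_1|$ on the corresponding hemisphere, and in particular $\av{(2|u_1|)^n}=2$. Thus (A5) holds with
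\[
\log\Lambda=\frac dn\varphi(n)-\varphi(d),\qquad\text{where }\ \varphi(s)=\log\av{|u_1|^s}.
\]
Up to an additive constant, $\varphi(s)=\log\Gamma(\frac{s+1}2)-\log\Gamma(\frac{s+n}2)$. Therefore
\begin{equation}\label{eq phi''}
\varphi''(s)=\sum_{i=0}^\infty\left(\frac1{(s+1+2i)^2}-\frac1{(s+n+2i)^2}\right).
\end{equation}
Suppose $\chi$ is continuous on $[0,n]$, with $\chi(0)=0$ and $\chi''\ge\varphi''$ on $(0,n)$. Then $\chi-\varphi$ is convex and vanishes at $0$, so
\[
\log\Lambda\le\frac dn\chi(n)-\chi(d).
\]

By \eqref{eq phi''},
\[
\varphi''(s)\le\sum_{i=0}^\infty\frac1{(s+2i)(s+2i+2)}=\frac1{2s}.
\]
The choice $\chi(s)=\frac12s\log s$ gives $\log\Lambda\le\frac d2\log\frac nd\le\frac n{2e}$.

If $n=4$, then \eqref{eq phi''} also gives $\varphi''(s)\le(s+1)^{-2}+(s+3)^{-2}$. The choice $\chi(s)=-\log(1+s)-\log(1+s/3)$ yields
\[
\log\Lambda\le G(d):=\log(1+d)+\log\Big(1+\frac d3\Big)-\frac d4\log\frac{35}3.
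\]
The function $G$ is concave, with $G(3/2)<0.401$, $0<G'(3/2)<0.01$, and $G'(8/5)<0$. Hence $G<0.402<\log(3/2)$.
\end{proof}

\section{The position of the origin}\label{sec origin}

Throughout this section, $n\ge3$, $0\le p<1$, and $I$ is $(d,\Lambda)$-admissible. We fix $K\in\kn$ with $o\in K$, write $h=h_K$, and assume that
\begin{equation}\label{eq solution}
h^{1-p}\,dF_K=c\,d\theta
\end{equation}
for a constant $c$. By \eqref{eq basic}, $c>0$.

The following reflection argument is the one used for the entropy point in \cite{GN,AGN}.

\begin{lemma}\label{lemma interior}
The origin is an interior point of $K$.
\end{lemma}

\begin{proof}
Suppose that $N=\{u\in\sn:h(u)=0\}$ is not empty. By \eqref{eq solution}, $\theta(N)=0$ and $dF_K=c\,h^{p-1}d\theta$ outside $N$. In particular, $h^{p-1}$ is integrable.

An interior point of $K$ has negative inner product with every $u\in N$, so $o\notin\conv N$. Let $e\in\sn$ be the direction of the point of $\conv N$ nearest to $o$. Then $e\cdot u>0$ for $u\in N$, and $h(e)=0$ by convexity.

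For $u\in\sn$ with $u\cdot e>0$, let $u'=u-2(u\cdot e)e$. Then
\[
h(u)\le h(u')+2(u\cdot e)h(e)=h(u').
\]
The inequality is strict near $u=e$, since $h(-e)>0$. Hence $\av{(u\cdot e)h^{p-1}}>0$. It follows that $\int u\cdot e\,dF_K>0$, contrary to \eqref{eq basic}.
\end{proof}

Thus $h>0$ and $dF_K=c\,h^{p-1}d\theta$. After a dilation of $K$, we may assume that
\begin{equation}\label{eq normalization}
A:=\av{h^p}=\av{h^{p-1}}.
\end{equation}
We keep this normalization for the rest of the section. It says that $\int h\,dF_K=|F_K|$. Hence, by \eqref{eq basic} and (A3),
\begin{equation}\label{eq r>1}
I(K)\ge1,\qquad r(K)\ge1.
\end{equation}
Define a probability measure $\mu$ and a convex function $\psi$ by
\[
d\mu=\frac{h^p\,d\theta}{A}=\frac{h\,dF_K}{I(K)},\qquad \psi(s)=\log\int_\sn h^{-s}\,d\mu.
\]
We have $\psi(0)=\psi(1)=0$. So $\psi\le0$ on $[0,1]$, while $\psi$ is nonnegative and nondecreasing on $[1,\infty)$. Note that
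\begin{equation}\label{eq A}
A=e^{-\psi(p)}\ge1,\qquad \av{h^{-n}}=Ae^{\psi(n+p)}.
\end{equation}

\begin{lemma}\label{lemma barycenter}
We have $\av{h^{p-1}u}=o$ and $\int_\sn h^{-2}\nabla h\,d\mu=o$.
\end{lemma}

\begin{proof}
The first identity is contained in \eqref{eq basic}. The function $h^{p-1}$ is locally Lipschitz on $\rn\setminus\{o\}$ and homogeneous of degree $p-1>1-n$. The divergence theorem on $B$ and polar coordinates give
\[
(p-1)\av{h^{p-2}\nabla h}=(n+p-2)\av{h^{p-1}u}=o.\qedhere
\]
\end{proof}

The next lemma is the key estimate. Set
\[
m=\frac{2n}{n+1}.
\]

\begin{lemma}\label{lemma key}
We have
\begin{equation}\label{eq key}
\frac{n-3}{n-1}\psi(n+p)+\frac{n+1}{n-1}\psi(m)\le\log\Lambda+d\log r(K).
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be the centroid of $K^*$, and let $L=(K^*-\xi)^*$. For $x\in\partial K$ we have $h_{K^*-\xi}(x)=1-x\cdot\xi>0$. Thus $x/(1-x\cdot\xi)\in\partial L$, and
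\[
V(L)=\frac1n\int_{\partial K}(1-x\cdot\xi)^{-n}\,x\cdot\nu_K(x)\,d\hm(x).
\]
By \eqref{eq BS}, $V(L)\le\omega_n/\av{h^{-n}}$.

Let $T(u)=1-\nabla h(u)\cdot\xi$. Since $F_K$ is absolutely continuous, $h$ is differentiable $F_K$-almost everywhere. By (A4), (A5), \eqref{eq r>1}, and \eqref{eq A},
\begin{equation}\label{eq T}
\begin{aligned}
\int_\sn T^{-n}\,d\mu&=\frac1{n\omega_nI(K)}\int_{\partial K}(1-x\cdot\xi)^{-n}\,x\cdot\nu_K(x)\,\Phi_K(x)\,d\hm(x)\\
&\le\Lambda\,r(K)^d\,\frac{V(L)}{\omega_n}\le\Lambda\,r(K)^de^{-\psi(n+p)}.
\end{aligned}
\end{equation}
On the other hand, Lemma \ref{lemma barycenter} gives $\int Th^{-2}d\mu=e^{\psi(2)}$. By H\"older's inequality,
\[
e^{\psi(m)}=\int_\sn(Th^{-2})^{\frac n{n+1}}(T^{-n})^{\frac1{n+1}}\,d\mu\le e^{\frac n{n+1}\psi(2)}\left(\int_\sn T^{-n}\,d\mu\right)^{\frac1{n+1}}.
\]
Together with \eqref{eq T}, this shows that
\begin{equation}\label{eq key0}
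\psi(n+p)+(n+1)\psi(m)-n\psi(2)\le\log\Lambda+d\log r(K).
\end{equation}

Finally, $2=\lambda n+(1-\lambda)m$ with $\lambda=\frac2{n(n-1)}$. Since $\psi$ is convex and $\psi(n)\le\psi(n+p)$,
\[
n\psi(2)\le\frac2{n-1}\psi(n+p)+\Big(n-\frac2{n-1}\Big)\psi(m).
\]
Substituting this into \eqref{eq key0} gives \eqref{eq key}.
\end{proof}

\begin{remark}\label{remark firey}
The functional $V/\omega_n$ is $(0,1)$-admissible. In this case \eqref{eq key} forces $\psi(m)=0=\psi(1)$, so $h$ is constant by the equality case of Jensen's inequality. This recovers the theorems of \cite{Andrews,CD,BCD} on equation \eqref{eq firey} for $n\ge3$ and $0\le p<1$.
\end{remark}

For a general functional we obtain a reverse H\"older inequality.

\begin{prop}\label{prop reverse}
If $n\ge4$, then $\av{h^{-n}}\le\Lambda^{\frac{n-1}{n-3}}A$.
\end{prop}

\begin{proof}
Let $k=h_{K-z}$, where $z$ is the Santal\'o point of $K$. By Lemma \ref{lemma barycenter}, $\av{kh^{p-1}}=A$. Put $s=\frac{n+p}{n+1}$. By H\"older's inequality and \eqref{eq k},
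\[
Ae^{\psi(s)}=\av{(kh^{p-1})^{\frac n{n+1}}(k^{-n})^{\frac1{n+1}}}\le A^{\frac n{n+1}}r(K)^{-\frac n{n+1}}.
\]
As $A\ge1$, this gives $n\log r(K)\le-(n+1)\psi(s)$. Since $s<1<m$ and $\psi(1)=0$, convexity yields
\[
-\psi(s)\le\frac{1-s}{m-1}\psi(m)=\frac{1-p}{n-1}\psi(m).
\]
Recalling that $r(K)\ge1$ and $d\le n$, we conclude that
\[
d\log r(K)\le\frac{n+1}{n-1}\psi(m).
\]
Hence \eqref{eq key} gives $\psi(n+p)\le\frac{n-1}{n-3}\log\Lambda$, and the result follows from \eqref{eq A}.
\end{proof}

\section{A Blaschke-Santal\'o type inequality away from the Santal\'o point}\label{sec santalo}

The results of this section do not use \eqref{eq solution}. Let $n\ge4$ and $K\in\ko$, and let $z$ be the Santal\'o point of $K$. We write
\[
h=h_K,\qquad k=h_{K-z},\qquad R=\max_{\sn}\frac kh.
\]
The number $R\geq1$ measures, in a linearly invariant way, how close the origin is to $\partial K$. We first bound it by a ratio of polar volumes.

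\begin{lemma}\label{lemma R}
We have $R\av{k^{-n}}\le(1+\frac1n)^n\av{h^{-n}}$.
\end{lemma}

\begin{proof}
Let $M=(K-z)^*$ and $g(y)=1+z\cdot y$. At the boundary point $u/k(u)$ of $M$, the affine function $g$ takes the value $h(u)/k(u)$. Hence $\min_Mg=1/R$.

Fix $y_0\in M$. A uniformly distributed point of $M$ can be written as $(1-t)y_0+t\zeta$. Here $\zeta\in\partial M$ is distributed according to the normalized cone measure $\pi$ with apex $y_0$, and $t\in[0,1]$ is independent of $\zeta$, with density $nt^{n-1}$. For $a,b>0$,
\[
\int_0^1\frac{nt^{n-1}\,dt}{((1-t)a+tb)^{n+1}}=\frac1{ab^n}.
\]
Therefore
\begin{equation}\label{eq cone}
\int_Mg^{-n-1}\,dy=\frac{V(M)}{g(y_0)}\int_{\partial M}g^{-n}\,d\pi.
\end{equation}

For $y_0=o$, the right side of \eqref{eq cone} equals $\omega_n\av{h^{-n}}$. Now choose $y_0$ with $g(y_0)=1/R$. Since the centroid of $M$ is $o$,
\[
1=g(o)=\frac1{n+1}g(y_0)+\frac n{n+1}\int g\,d\pi,
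\]
and so $\int g\,d\pi\le1+\frac1n$. By Jensen's inequality, the right side of \eqref{eq cone} is at least $R\,V(M)(1+\frac1n)^{-n}$. Since $V(M)=\omega_n\av{k^{-n}}$, the lemma follows.
\end{proof}

We shall use the following constants:
\begin{equation}\label{eq constants}
(R_n,\beta,\gamma)=
\begin{cases}
(17/2,\ 3,\ 6/5),&\text{if }n=4,\\
(2^{n-1},\ 3,\ 6/5),&\text{if }5\le n\le12,\\
(2^{(n-1)/2},\ 2,\ 1/2),&\text{if }n\ge13.
\end{cases}
\end{equation}
They satisfy
\begin{equation}\label{eq Rn}
\big(1+\gamma(1-R_n^{-1})\big)^{n-1}\ge R_n.
\end{equation}
For $n=4$ this reads $(35/17)^3\ge17/2$. In the other two cases, the base on the left exceeds $2$ and $\sqrt2$, respectively.

The next lemma is elementary. It will be applied to each pair of antipodal directions.

\begin{lemma}\label{lemma two point}
Let $|a|<1$ and $|b|\le\frac{n-1}{n+1}$. Set
\begin{equation}\label{eq wD}
w=\left(\frac{(1+b)^{-n}+(1-b)^{-n}}2\right)^{-1/n},\qquad D=1-a^2+\beta a(a-b).
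\end{equation}
Then $w\le\min\{1,D\}$. Moreover, if $\Theta\ge1$ and $\frac{1-b^2}{1-a^2}\le\Theta R_n$, then
\begin{equation}\label{eq two point}
w^n\le\Theta(1-a^2)D^{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
Jensen's inequality with the weights $(1\pm b)/2$ gives
\[
\frac{(1+b)^n+(1-b)^n}2\ge(1+b^2)^{n-1}.
\]
Hence
\begin{equation}\label{eq w}
w^n\le\frac{(1-b^2)^n}{(1+b^2)^{n-1}}.
\end{equation}
In particular, $w\le1-b^2$.

If $\beta=2$, then $D=1-b^2+(a-b)^2\ge w$. If $\beta=3$, then $D\ge1-\frac98b^2$. In this case $n\le12$, so $b^2\le(11/13)^2<13/18$. By concavity, $(1+b^2)^{3/4}\ge1+\frac23b^2$. Thus \eqref{eq w} and $n\geq4$ give
\[
w\le\frac{1-b^2}{1+\frac23b^2}\le1-\frac98b^2\le D,
\]
where the middle inequality holds because $b^2\le13/18$. This proves the first claim.

If $|a|\le|b|$, then $w\le1-a^2$, and \eqref{eq two point} follows from $w\le D$. Assume that $|a|>|b|$, and put
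\[
s=\frac{|b|}{|a|},\qquad x=\frac{a^2-b^2}{1-b^2}.
\]
Then $0<x\le a^2$, so $b^2\ge s^2x$. Also $1-a^2=(1-x)(1-b^2)$, and
\[
D\ge1-b^2+(|a|-|b|)\big((\beta-1)|a|-|b|\big)=(1-b^2)\left(1+x\,\frac{\beta-1-s}{1+s}\right).
\]
Since $\frac1{1+s}\ge\frac{8-4s}9$, we have
\[
s^2+\frac{\beta-1-s}{1+s}\ge s^2-\frac{4\beta}9s+\frac{8\beta}9-1\ge\frac{8\beta}9-\frac{4\beta^2}{81}-1\ge\gamma.
\]
Combining these estimates with \eqref{eq w}, we obtain
\[
\frac{(1-a^2)D^{n-1}}{w^n}\ge(1-x)\left[(1+s^2x)\left(1+x\,\frac{\beta-1-s}{1+s}\right)\right]^{n-1}\ge(1-x)(1+\gamma x)^{n-1}=:P(x).
\]

Let $x_0=1-R_n^{-1}$. The function $P$ is log-concave, $P(0)=1$, and $P(x_0)\ge1$ by \eqref{eq Rn}. So $P\ge1$ on $[0,x_0]$. If $x>x_0$, then \eqref{eq Rn} gives $P(x)\ge(1-x)R_n\ge1/\Theta$. In both cases \eqref{eq two point} follows.
\end{proof}

We can now prove the inequality in the title of this section. Its first hypothesis says that the origin is the entropy point of \cite{GN,AGN}, and its second is a choice of scale.

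\begin{prop}\label{prop santalo}
Let $0\le p<1$. Suppose that $\av{h^{p-1}u}=o$ and $\av{h^p}=\av{h^{p-1}}=A$. Then
\[
A\le\av{k^{-n}}\max\{1,R/R_n\}.
\]
\end{pr\end{prop}

\begin{proof}
Let $\Theta=\max\{1,R/R_n\}$. The functions $h$ and $k$ have the same even part $H$, so we may write
\[
h=H(1+a),\qquad k=H(1+b),
\]
with odd functions $a$ and $b$. We have $|a|<1$, and $|b|\le\frac{n-1}{n+1}$ by \eqref{eq k}. At least one of $k(u)/h(u)$ and $k(-u)/h(-u)$ is at most $1$. Hence
\[
\frac{1-b^2}{1-a^2}=\frac{k(u)k(-u)}{h(u)h(-u)}\le R\le\Theta R_n,
\]
and Lemma \ref{lemma two point} applies at every $u$. The functions $w$ and $D$ defined by \eqref{eq wD} are even.

Let $Q=\frac12\big((1+a)^{p-1}+(1-a)^{p-1}\big)$. By Jensen's inequality, $Q\le(1-a^2)^{p-1}$. We can write
\[
(1+a)^{p-1}=Q(1-\tau a),\qquad\text{where }\ \tau a=\tanh\big((1-p)\artanh a\big),
\]
with $\tau=1-p$ where $a=0$. The function $\tau$ is even. Since $\tanh$ is increasing and concave on $[0,\infty)$, we have $1-p\le\tau\le1$.

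The hypothesis $\av{h^{p-1}u}=o$ implies that $\av{h^{p-1}((1-\beta)h+\beta k)}=A$. Taking even parts of the integrands, we find
\begin{equation}\label{eq three}
\av{k^{-n}}=\av{(wH)^{-n}},\qquad A=\av{H^{p-1}Q},\qquad A=\av{H^pQ\,(1-\tau+\tau D)}.
\end{equation}
For the last identity, note that the even part of $(1-\tau a)(1+(1-\beta)a+\beta b)$ is $1+\tau a((\beta-1)a-\beta b)=1+\tau(D-1)$.

Put $\eta=n+p$ and
\[
y=\max\left\{1,\frac w{\Theta(1-a^2)}\right\}.
\]
Lemma \ref{lemma two point} says that $w\le1$ and $wy^{1/(n-1)}\le D$. Moreover, $w^{1-p}Q\le(\Theta y)^{1-p}\le\Theta y^\tau$. Therefore
\begin{equation}\label{eq pointwise}
w\,(w^{1-p}Q)^{\frac1{\eta-1}}\le\Theta^{\frac1{\eta-1}}\big(wy^{\frac1{n-1}}\big)^\tau\le\Theta^{\frac1{\eta-1}}D^\tau\le\Theta^{\frac1{\eta-1}}(1-\tau+\tau D).
\end{equation}
We now apply H\"older's inequality to the factorization
\[
H^{p-1}Q=\big[(wH)^{-n}\big]^{\frac1\eta}\Big[H^pQ\,w\,(w^{1-p}Q)^{\frac1{\eta-1}}\Big]^{\frac{\eta-1}\eta}.
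\]
By \eqref{eq three} and \eqref{eq pointwise}, the result is
\[
A\le\av{k^{-n}}^{\frac1\eta}\,\Theta^{\frac1\eta}A^{\frac{\eta-1}\eta}.
\]
This is the desired inequality.
\end{proof}

\section{Uniqueness}\label{sec proofs}

We first prove the general theorem and then verify its hypothesis for each functional.

\begin{theorem}\label{thm general}
Let $n\ge4$ and $0\le p<1$. Let $I$ be a $(d,\Lambda)$-admissible functional with
\begin{equation}\label{eq condition}
\Big(1+\frac1n\Big)^n\Lambda^{\frac{n-1}{n-3}}<R_n,
\end{equation}
where $R_n$ is given by \eqref{eq constants}. If $K\in\kn$, $o\in K$, and $h_K^{1-p}dF_K$ is a multiple of $d\theta$, then $K$ is a ball centered at the origin.
\end{theorem}

\begin{proof}
By Lemma \ref{lemma interior}, $K\in\ko$. Normalize $K$ by \eqref{eq normalization}, and let $z$, $k$, and $R$ be as in Section \ref{sec santalo}. By Lemma \ref{lemma barycenter}, Proposition \ref{prop santalo} applies to $K$.

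Suppose that $R>R_n$. Then Proposition \ref{prop santalo}, Lemma \ref{lemma R}, and Proposition \ref{prop reverse} give
\[
AR_n\le R\av{k^{-n}}\le\Big(1+\frac1n\Big)^n\av{h^{-n}}\le\Big(1+\frac1n\Big)^n\Lambda^{\frac{n-1}{n-3}}A.
\]
This contradicts \eqref{eq condition}, so $R\le R_n$.

Now \eqref{eq A}, Proposition \ref{prop santalo}, \eqref{eq k}, and \eqref{eq r>1} give
\[
1\le A\le\av{k^{-n}}\le r(K)^{-n}\le1.
\]
Hence equality holds in the Blaschke-Santal\'o inequality, and $k$ is even. Since $h-k$ is linear, Lemma \ref{lemma barycenter} and the evenness of $k$ imply that
\[
\av{(h^{p-1}-k^{p-1})(h-k)}=0.
\]
The integrand is negative wherever $h\ne k$, so $h=k$. Thus $\av{h^{-n}}=1=\av{h^{p-1}}$. As $0<1-p<n$, the equality case of Jensen's inequality shows that $h\equiv1$.
\end{proof}

\subsection{Chord measures}

\begin{proof}[Proof of Theorem \ref{thm chord}]
For $I=I_q/I_q(B)$, the measure $F_K$ is a constant multiple of $F_q(K,\cdot)$. It therefore suffices to check \eqref{eq condition} for the constants in Lemma \ref{lemma admissible}.

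For $n=4$, we have $(5/4)^4(3/2)^3<8.25<17/2$. For $n=5$, we have $(6/5)^5e^{5/e}<15.7<16$. For $n\ge6$, the logarithm of the left side of \eqref{eq condition} is at most
\[
1+\frac{n(n-1)}{2e(n-3)}=1+\frac1{2e}\Big(n+2+\frac6{n-3}\Big).
\]
If $6\le n\le12$, this is at most $1+\frac{n+4}{2e}<(n-1)\log2$. If $n\ge13$, it is at most $1+\frac{n+3}{2e}<\frac{n-1}2\log2$. Both inequalities between linear functions of $n$ follow by comparing the slopes and the values at the smallest $n$.
\end{proof}

\begin{remark}\label{remark low}
The assumption $n\ge4$ is needed mainly because of the coefficient $\frac{n-3}{n-1}$ in \eqref{eq key}. For $n=3$, that inequality controls only $\psi(3/2)$, which is not enough to bound $R$. For $n=2$ and $p=0$, the second identity of Lemma \ref{lemma barycenter} holds for every position of the origin and carries no information. We expect that Theorem \ref{thm chord} is true in these dimensions, but we have no proof when $1<q<n+1$.
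\end{remark}

\subsection{Torsional rigidity and the first eigenvalue}\label{sec variational}

Let $U_K$ be the solution of $-\Delta U=1$ in $\Int K$ with zero boundary values, and let $\mathcal T(K)=\int_KU_K$. Let $\lambda(K)$ be the first Dirichlet eigenvalue of $\Int K$, and let $W_K$ be the positive eigenfunction with unit $L^2$ norm. The gradients of $U_K$ and $W_K$ have nontangential limits almost everywhere on $\partial K$. The \emph{torsion measure} and the \emph{first eigenvalue measure} of $K$ are the images under $\nu_K$ of $|\nabla U_K|^2d\hm$ and $|\nabla W_K|^2d\hm$, respectively. By Colesanti-Fimiani \cite{ColFim} and Jerison \cite{Jerison}, the integrals of $h_L$ against these measures are the derivatives of $\mathcal T(K+tL)$ and $-\lambda(K+tL)$ at $t=0^+$.

\begin{proof}[Proof of Theorem \ref{thm torsion}]
Consider first $I=\mathcal T/\mathcal T(B)$, with $d=2$ and $\Phi_K=n^2|\nabla U_K|^2$. Property (A2) follows from Borell's inequality \cite{Borell}, and (A3) is the Saint-Venant inequality. Payne's gradient estimate for convex domains (see \cite{Sperb}) and Talenti's comparison theorem \cite{Talenti} give
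\[
|\nabla U_K|^2\le2\max U_K\le r(K)^2/n.
\]
So $I$ is $(2,n)$-admissible. Condition \eqref{eq condition} holds because $en^{3/2}<2^{n-1}$ for $7\le n\le12$, and $en^{6/5}<2^{(n-1)/2}$ for $n\ge13$.

Next, consider $I=(\lambda(B)/\lambda)^{n/2}$, with $d=0$ and
\[
\Phi_K=\frac{n\omega_n\lambda(B)^{n/2}}{2\lambda(K)^{1+n/2}}\,|\nabla W_K|^2.
\]
Property (A2) follows from the Brascamp-Lieb inequality for $\lambda$ \cite{BL}, and (A3) is the Faber-Krahn inequality. Let $y\in K$ have distance $\delta$ from $\partial K$. The Dirichlet heat kernel of $K$ is dominated by that of the supporting half-space nearest to $y$. Hence, by the Cauchy-Schwarz inequality, for every $t>0$,
\[
W_K(y)^2\le e^{2\lambda(K)t}(8\pi t)^{-n/2}\big(1-e^{-\delta^2/(2t)}\big)\le e^{2\lambda(K)t}(8\pi t)^{-n/2}\frac{\delta^2}{2t}.
\]
Take $t=n/(4\lambda(K))$, and let $y$ approach the boundary along a normal. Since $\omega_n\le(2\pi e/n)^{n/2}$, we obtain
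\[
\Phi_K\le\omega_n\left(\frac{e\lambda(B)}{2\pi n}\right)^{n/2}\le\left(\frac{e\sqrt{\lambda(B)}}n\right)^n=:\Lambda.
\]
The number $\sqrt{\lambda(B)}$ is the first positive zero of the Bessel function $J_{n/2-1}$, which is $(\frac12+o(1))n$. Thus $\Lambda^{1/n}\to e/2<\sqrt2$, and \eqref{eq condition} holds for all large $n$.

In both cases, Theorem \ref{thm general} completes the proof.
\end{proof}

\end{document}
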